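# The Tracy–Widom Formula at Positive Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the limiting distribution of the largest eigenvalue of the Gaussian $\beta$-ensemble for arbitrary real $\beta>0$. The Painlevé II equation is the Euler–Lagrange equation of the energy $\int(q'^2+xq^2+q^4)\,dx$. We show that at each temperature $\theta>0$ this energy has a unique Gibbs state $q_\theta$, which tends to the Hastings–McLeod solution as $\theta\to0$. The formula $\exp(-\int_s^\infty(x-s)q^2dx)$, known for $\beta=2$, holds exactly for every $\beta>2$ if $q$ is replaced by $q_{\beta/2-1}$ and the result is averaged. For every $\beta>0$, the point at which $q_{\beta/2}$ vanishes has the Tracy–Widom $\beta$ distribution. Both results come from finite $N$ identities, one of which expresses the ensemble of index $\beta+2$ in terms of the ensemble of index $\beta$.

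## I. Introduction

In the Gaussian ensemble of size $N$ and index $\beta=2\theta$, the eigenvalues have density proportional to
$$\prod_{j<k}|\lambda_j-\lambda_k|^{2\theta}\prod_j e^{-\lambda_j^2/2}.\tag{1}$$
Write $G_{N,\theta}(t)$ for the distribution function of the largest one. Ramírez, Rider and Virág [14] proved that for every $\theta>0$ the weak limit
$$G_\theta(s)=\lim_{N\to\infty}G_{N,\theta}\bigl(2\sqrt{\theta N}+(\theta N)^{-1/6}s\bigr)\tag{2}$$
exists. In their normalization $G_\theta(s)=F_\beta(\theta^{-2/3}s)$, where $F_\beta$ is the distribution function of minus the lowest Dirichlet eigenvalue of $-d^2/dx^2+x+2\beta^{-1/2}B'(x)$ on the half-line.

Let $q$ be the Hastings–McLeod solution [10] of
$$q''=xq+2q^3,\qquad q(x)\sim{\rm Ai}(x)\quad(x\to\infty).$$
Tracy and Widom found [17] that
$$G_1(s)=\exp\Bigl(-\int_s^\infty(x-s)\,q(x)^2\,dx\Bigr).\tag{3}$$
They then expressed the orthogonal and symplectic ensembles in terms of the unitary one [18], obtaining
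$$G_{1/2}(2^{-2/3}s)=G_1(s)^{1/2}e^{-\frac12\int_s^\infty q},\qquad G_2(s)=G_1(s)^{1/2}\cosh\Bigl(\frac12\int_s^\infty q\Bigr).\tag{4}$$

For general $\beta$, Bloemendal and Virág [2] characterized $F_\beta$ by a linear boundary value problem, and Duan [4] has recently obtained both tail expansions to all orders. Painlevé II representations were sought for even $\beta$ by Rumanov [16], and for $\beta=6$ in [9, 12]. Wang and Xu [19] have now established them for all even $\beta$. They point to the problem of finding analogues of (3) and (4) for general $\beta>0$, and we know of none for the remaining values. The purpose of this paper is to give one for every real $\beta>0$.

Consider the formal measure
$$\exp\Bigl(-\frac1\theta\int(q'^2+xq^2+q^4)\,dx\Bigr)\,Dq,\tag{5}$$
whose stationary points are the solutions of Painlevé II. If the field had $n$ components, the kinetic term would make $|q|^2$ a squared Bessel process of dimension $n$. We take $n=0$.

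To be precise, let $P^0_{T,z}$ be the law of the Feller diffusion
$$d\zeta_x=\sqrt{2\theta\zeta_x}\,dB_x\quad(x\ge T),\qquad \zeta_T=z\ge0.$$
It is absorbed at $0$ at a finite time $\tau$, with $P^0_{T,z}(\tau\le T+r)=e^{-z/\theta r}$. Define the probability measure
$$P_{T,z}=\frac1{Q(T,z)}\exp\Bigl(-\frac1\theta\int_T^\infty(x\zeta_x+\zeta_x^2)\,dx\Bigr)P^0_{T,z}.\tag{6}$$
The weight is bounded, since $x\zeta+\zeta^2\ge-\min(x,0)^2/4$.

A *Gibbs state at temperature $\theta$* is a law on continuous functions $\zeta:\mathbf R\to[0,\infty)$ with two properties. Almost surely $\zeta$ is not identically zero. For every $T$, the conditional law of $\zeta|_{[T,\infty)}$ given $\zeta|_{(-\infty,T]}$ is $P_{T,\zeta_T}$. We put $q_\theta=\sqrt\zeta$. This function is positive to the left of a finite point $\tau$ and vanishes from $\tau$ on.

**Theorem 1.** *For each $\theta>0$ there is exactly one Gibbs state $P$. It is the limit of $P_{T,T^2}$ as $T\to-\infty$, in total variation on every half-line $[s,\infty)$. For all real $s$,*
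$$G_{\theta+1}(s)=E\exp\Bigl(-\int_s^\infty(x-s)\,q_\theta(x)^2\,dx\Bigr),\tag{7}$$
$$G_\theta(s)=P(\tau\le s).\tag{8}$$

**Theorem 2.** *For every $s$, $\int_s^\infty|q_\theta^2-q^2|\,dx\to0$ in probability as $\theta\to0$.*

Thus (3) is the zero temperature case of a formula that holds for all $\beta\ge2$. The symplectic formula in (4) evaluates the same average at temperature $1$. Formula (8) covers all $\beta>0$, including the orthogonal case. These formulas are functional integrals, so for $\beta=1$ and even $\beta$ they are less explicit than those of [18, 19]. What they add is a single Painlevé II representation, with no arithmetic condition on $\beta$, in which $\beta$ enters only as the temperature.

By the Ray–Knight theorem [15, Chap. XI], $2\zeta/\theta$ under $P^0_{T,z}$ is the occupation density of a Brownian path. Hence (8) has the following restatement.

**Corollary.** *Start a standard Brownian motion at $T$ and reflect it upwards there. Stop it when its occupation density $\ell_x$ at $x=T$ reaches $4T^2/\beta$. Weight the path by $\exp(-\int(\frac12x\ell_x+\frac\beta8\ell_x^2)\,dx)$ and normalize. As $T\to-\infty$, the law of its maximum converges to $G_{\beta/2}$.*

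This is the Edwards model of a self-repelling polymer, placed in a uniform field. Squared Bessel processes were used for the model without a field in [11]. The square of the local time also occurs, with the opposite sign, in the stochastic Airy semigroup of Gorin and Shkolnikov [8]. A different appearance of Painlevé II as a saddle point equation, for $\beta\to\infty$, is studied in [3].

The main step is a differential equation, (13) below, for an averaged characteristic polynomial of the ensemble of index $\beta$. One side of it is the finite $N$ Bloemendal–Virág operator of index $\beta+2$. The idea of looking for this shift comes from the coset construction [7] and the blowup equations [13], which were connected with the Painlevé equations in [1]. The proofs use none of that theory.

Section II derives the differential equations. Section III turns them into finite $N$ versions of (7) and (8). Section IV takes the edge limit and proves Theorem 1, and Section V proves Theorem 2. Those two sections use four facts about the measures (6), which are proved in Section VI.

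## II. The Finite $N$ Gaussian Ensembles

Let $J$ be the $N\times N$ symmetric tridiagonal matrix with independent entries, where $J_{ii}$ is standard normal and $J_{i,i+1}^2$ is Gamma distributed with shape $\theta(N-i)$ and scale $1$. By Dumitriu and Edelman [5], its eigenvalues have density (1). Moreover the squares $w_1,\dots,w_N$ of the first components of its normalized eigenvectors are independent of the eigenvalues and have the Dirichlet$(\theta,\dots,\theta)$ law.

For $\mu\ge0$ add $\mu$ to $J_{11}$, and let $W(t,\mu)$ be the distribution function of the largest eigenvalue. Then $W$ is nonincreasing in $\mu$, and $W(t,0)=G_{N,\theta}(t)$. Since $J_{11}=\sum w_i\lambda_i$, the shift multiplies the density by $\exp(\mu\sum w_i\lambda_i-\mu^2/2)$.

We use the variables $u_i=t-\lambda_i$. For $u\in(0,\infty)^m$ with $m\le N$, set
$$K=\prod_{i=1}^m(1-u_iy)^{-\theta}=\sum_{r\ge0}g_r(u)\,y^r,$$
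$$k(u,\mu)=E\,e^{-\mu\sum_{i\le m}w_iu_i}=\sum_{r\ge0}\frac{(-\mu)^rg_r(u)}{(\theta N)_r},$$
$$\omega=\prod_{i<j}|u_i-u_j|^{2\theta}\prod_{i=1}^m u_i^{\nu-1}e^{-(t-u_i)^2/2}.$$
We need two choices of $(m,\nu)$. With $(m,\nu)=(N,1)$, and $C_N$ the normalizing constant of (1),
$$W(t,\mu)=C_N\,e^{\mu t-\mu^2/2}\int\omega k\,du.\tag{9}$$
With $(m,\nu)=(N-1,2\theta)$ and $\Pi=\prod_i(u_i+z)$, we define for $z\ge0$
$$X(t,\mu,z)=NC_N\,z\,e^{-(t-\mu)^2/2}\int\omega k\,\Pi\,du.\tag{10}$$
This is a polynomial in $z$ with nonnegative coefficients. The density of the largest eigenvalue is obtained by placing one eigenvalue at $t$, so
$$X(t,\mu,0)=0,\qquad X_z(t,\mu,0)=W_t(t,\mu).\tag{11}$$

Introduce the operators
$$\mathcal A=\mu\partial_\mu^2+(\mu^2-t\mu+\theta N)\partial_\mu,\qquad \mathcal M=z\bigl[\theta\partial_z^2-(t+z)\partial_z+N\bigr].$$

*Proposition.* We have
$$\theta W_t+\mathcal AW=0,\tag{12}$$
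$$(\theta+1)X_t+\mathcal AX=\mathcal MX,\tag{13}$$
$$X_t=\mathcal MX\quad\text{at }\mu=0.\tag{14}$$

Equation (12) is the finite $N$ form of the equation in [2]. Equation (14) is of the type known for Selberg correlation integrals [6].

*Proof.* Write $\partial_i=\partial/\partial u_i$, $p=\sum u_i$, $e_i=(1-u_iy)^{-1}$ and $D=y\partial_y$. Then $\partial_iK=\theta ye_iK$ and $(D+\theta m)K=\theta\sum e_iK$. It follows that
$$\sum\partial_iK=y(D+\theta m)K,\qquad\sum u_i\partial_iK=DK,\qquad\sum u_i^2\partial_iK=(\partial_y-\theta p)K.$$
Using also $u_ie_i-u_je_j=(u_i-u_j)e_ie_j$ and $De_i=e_i^2-e_i$, we get
$$\Bigl(\sum u_i\partial_i^2+2\theta\sum_{i\ne j}\frac{u_i\partial_i}{u_i-u_j}\Bigr)K
=y\Bigl[\theta(\theta+1)\sum(e_i^2-e_i)+2\theta^2\sum_{i<j}e_ie_j\Bigr]K,$$
and the right side equals $y(D+\theta m)(D+\theta m-\theta)K$.

Let $\mathcal L$ be the operator on the left plus $\nu\sum\partial_i$. Then
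$$\mathcal LK=y(D+\theta m)(D+\theta(m-1)+\nu)K.$$
For both choices of $(m,\nu)$, one of the two factors is $D+\theta N$. The other is $D+\gamma$, where $\gamma=\theta(N-1)+1$ for the first choice and $\gamma=\theta(N-1)$ for the second. Comparing coefficients gives
$$\mathcal Lk=-\mu(\mu\partial_\mu+\gamma)k,\qquad\sum u_i\partial_ik=\mu k_\mu,\qquad\sum u_i^2\partial_ik=-(\mu\partial_\mu+\theta N)k_\mu-\theta pk.$$
Since $p\,\omega=\omega_t+mt\,\omega$, we conclude that
$$\sum\partial_i(u_i\omega\,\partial_ik)=\omega\Bigl(\mathcal L+\sum u_i(t-u_i)\partial_i\Bigr)k=\mathcal B(\omega k),\tag{15}$$
where
$$\mathcal B=\mu\partial_\mu^2+(\theta N+t\mu-\mu^2)\partial_\mu+\theta\partial_t+\theta mt-\gamma\mu.$$
With $\varphi=\mu t-\mu^2/2$, a direct computation gives
$$e^{\varphi}\mathcal Be^{-\varphi}=\theta\partial_t+\mathcal A+\theta(m-N)t+\bigl(\theta(N-1)+1-\gamma\bigr)\mu.\tag{16}$$

The integrations by parts below have no boundary terms. Indeed $u_i\omega$ vanishes at $u_i=0$, $\omega$ vanishes on the diagonals, and there is Gaussian decay at infinity.

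*The equation for $W$.* For the first choice of $(m,\nu)$, integrate (15) and apply (16). This gives (12).

*The equation for $X$.* For the second choice, put
$$Y=\int\omega k\,\Pi\,du,\qquad R=\int\omega\,\Pi\sum\frac{u_i\partial_ik}{u_i+z}\,du.$$
Multiplying (15) by $\Pi$ and integrating by parts gives $\mathcal BY=-R$.

We obtain a second expression for $R$ from
$$0=\int\sum_i\partial_i\Bigl(\frac{\Pi}{u_i+z}\,u_i\omega k\Bigr)du
=R+\int\omega k\sum_i\frac{\Pi}{u_i+z}\Bigl[2\theta+u_i(t-u_i)+2\theta\sum_{j\ne i}\frac{u_i}{u_i-u_j}\Bigr]du.$$
The sums here are
$$\sum_i\frac{\Pi}{u_i+z}=\Pi_z,\qquad\sum_{i\ne j}\frac{\Pi\,u_i}{(u_i+z)(u_i-u_j)}=\frac z2\,\Pi_{zz},$$
$$\sum_i\frac{\Pi\,u_i(t-u_i)}{u_i+z}=\bigl[(N-1)(t+z)-p\bigr]\Pi-z(t+z)\Pi_z.$$
Eliminating $R$, we find
$$(\mathcal B+\partial_t)Y=\theta zY_{zz}+\bigl(2\theta-z(t+z)\bigr)Y_z+(N-1)zY.$$
Equivalently, $(\mathcal B+\partial_t)(zY)=(\mathcal M+t)(zY)$. Now $X$ is a constant times $e^{\varphi-t^2/2}zY$. By (16), conjugation by $e^{\varphi-t^2/2}$ turns $\mathcal B+\partial_t$ into $(\theta+1)\partial_t+\mathcal A+t$. This proves (13).

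Finally, at $\mu=0$, differentiating (10) in $t$ inserts the factor $p-Nt$ in the integral, and differentiating in $\mu$ inserts $t-p/N$. So $\mathcal AX=\theta NX_\mu=-\theta X_t$ there, and (13) reduces to (14). ∎

We also need some crude estimates, in which $N$ is fixed. Let $\Phi$ be the standard normal distribution function.

*Lemma 1.* We have $W(t,\mu)\le\Phi(t-\mu)$, and $\sup_{\mu\ge0}|W(t,\mu)-\Phi(t-\mu)|\to0$ as $t\to\infty$. For $t$ bounded below and $\mu,z\ge0$,
$$0\le X(t,\mu,z)\le Cz(1+z)^{N-1}e^{-(t-\mu)^2/4}.$$

*Proof.* The largest eigenvalue is at least $\mu+J_{11}$, and the difference tends to zero almost surely as $\mu\to\infty$. For bounded $\mu$, both $W$ and $\Phi(t-\mu)$ tend to $1$. This proves the statements about $W$.

For $X$ we use $u_i+z\le(1+u_i)(1+z)$. When $t$ is bounded, $k\le1$ suffices. It also suffices when $t\ge1$ and $\mu\le t/2$, since the Gaussian factor in (10) then absorbs any power of $t$.

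Suppose $t\ge1$ and $\mu\ge t/2$. Let $\Gamma$ be a Gamma$(\theta N)$ variable independent of $w$. The $\Gamma w_i$ are independent Gamma$(\theta)$ variables, so
$$P(\Gamma\le1)\,k(u,\mu)\le E\,k(u,\mu\Gamma)=\prod(1+\mu u_i)^{-\theta}\le\prod(\mu u_i)^{-\theta}.$$
The integral in (10) is therefore $O\bigl((1+z)^{N-1}(t/\mu)^{\theta(N-1)}\bigr)$, which is enough. ∎

## III. From $\beta$ to $\beta+2$

Put $\tilde X=e^{-(z^2+2tz)/4\theta}X$. For any constant $c$, conjugation by this exponential turns $c\partial_t-\mathcal M$ into $c\partial_t-\theta z\partial_z^2+V_c$, where
$$V_c(t,z)=\frac z\theta\Bigl[\frac{(t+z)^2}4-\theta N+\frac{c-\theta}2\Bigr].$$
This potential is bounded below when $t$ is bounded below, and it is nonnegative for large $t$. The operator $\theta z\partial_z^2$ is the generator of the Feller diffusion. For $c>0$ define
$$Q_c(t,z)=E^0_{t,z}\exp\Bigl(-\int_t^\infty V_c\bigl(t+c(x-t),\zeta_x\bigr)\,dx\Bigr).$$
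This function is bounded for $t$ bounded below, and it tends to $1$ as $z\to0$. By the Feynman–Kac formula and interior parabolic regularity, it is a smooth solution in $z>0$ of
$$c\,u_t+\theta zu_{zz}-V_cu=0.\tag{17}$$
We write $\langle f,u\rangle=\int_0^\infty fu\,dz/(\theta z)$.

*Lemma 2.* Let $u$ be a bounded solution of (17) on a time interval, tending to a constant $u_0$ as $z\to0$. Let $f(t,z)$ be smooth for $z\ge0$, with $f(t,0)=0$. Assume that $f$ and its derivatives decay rapidly in $z$, locally uniformly in $t$. Then
$$c\frac d{dt}\langle f,u\rangle=\langle cf_t-\theta zf_{zz}+V_cf,\;u\rangle-u_0f_z(t,0).$$

*Proof.* Replace $f$ by $\chi f$, where $\chi(z)$ is a smooth cutoff that rises from $0$ to $1$ on $[\delta,2\delta]$ and returns to $0$ on $[1/\delta,2/\delta]$. Using (17) and integrating by parts twice gives the term $-\int(\chi f)_{zz}u\,dz$.

Near the origin, $2\chi'f_z+\chi''f$ is bounded in $L^1$, and its integral tends to $f_z(t,0)$. Its contribution therefore tends to $-u_0f_z(t,0)$. The cutoff at infinity contributes nothing in the limit. Integrate in $t$ and let $\delta\to0$. ∎

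*The finite $N$ field.* Define measures on $[0,\infty)$ by
$$\nu_t=G_{N,\theta}(t)\,\delta_0+\tilde X(t,0,z)\,\frac{dz}{\theta z}.$$
For bounded continuous $\phi$, apply Lemma 2 with $c=1$, $f=\tilde X|_{\mu=0}$ and
$$u(T,z)=E^0_{T,z}\Bigl[e^{-\int_T^tV_1(x,\zeta_x)dx}\phi(\zeta_t)\Bigr],\qquad u_0=\phi(0).$$
By (11) and (14), $\int u(T,z)\,\nu_T(dz)$ is independent of $T<t$. Hence it equals $\int\phi\,d\nu_t$.

By Lemma 1, the mass of $\nu_t$ tends to $1$ as $t\to\infty$. Taking $\phi=1$ gives $\int Q_1(T,z)\,\nu_T(dz)=1$. It follows that
$$\int\nu_T(dz)\,e^{-\int_T^\infty V_1(x,\zeta_x)dx}\,P^0_{T,z}$$
are probability measures, consistent as $T$ varies. They define a law $P_N$ on paths indexed by $\mathbf R$, under which $\zeta_t$ has distribution $Q_1(t,z)\,\nu_t(dz)$. In particular,
$$P_N(\tau\le t)=G_{N,\theta}(t).\tag{18}$$

**Theorem 3.** *Let*
$$Z_N(t)=E_N\exp\Bigl(-\int_t^\infty\zeta_x\Bigl[\frac12+\frac{(x-t)\bigl(2x+2\zeta_x+\theta(x-t)\bigr)}4\Bigr]dx\Bigr),\tag{19}$$
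*and let $M$ be a positive integer. If $(\theta+1)M\ge\theta N$, then $G_{M,\theta+1}\le Z_N$. If $(\theta+1)M\le\theta N$, then $G_{M,\theta+1}\ge Z_N$. In particular, $G_{M,\theta+1}=Z_N$ when $(\beta+2)M=\beta N$.*

For $\beta=2$ this expresses the symplectic ensemble of size $M$ in terms of the unitary ensemble of size $2M$.

*Proof.* Take $c=\theta+1$ and set
$$Z(t,\mu)=W(t,\mu)+\langle\tilde X(t,\mu,\cdot),Q_c(t,\cdot)\rangle.$$
The integrand in (19) equals $V_c(t+c(x-t),\zeta_x)-V_1(x,\zeta_x)$. Therefore
$$Z_N(t)=\int Q_c(t,z)\,\nu_t(dz)=Z(t,0).$$

Lemma 2, with (11) and (13), gives $(c\partial_t+\mathcal A)\langle\tilde X,Q_c\rangle=-W_t$. By (12), $(c\partial_t+\mathcal A)W=W_t$. Hence
$$(c\partial_t+\mathcal A)Z=0.$$
By Lemma 1, $Z\to0$ as $\mu\to\infty$, locally uniformly in $t$. By the same lemma, $Z-\Phi(t-\mu)\to0$ as $t\to\infty$, uniformly in $\mu$.

Let $W^*$ be the function (9) for the ensemble with parameters $(M,\theta+1)$. It has the same two limits, and (12) shows that
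$$(c\partial_t+\mathcal A)(W^*-Z)=(\theta N-cM)\,W^*_\mu.$$
If $cM\ge\theta N$, the right side is nonnegative. For $\delta>0$, consider $W^*-Z+\delta(t-t_1)$ on $[t_0,t_1]\times[0,\infty)$. Applying $c\partial_t+\mathcal A$ to it gives a strictly positive result. So it has no maximum with $t<t_1$, even on the boundary $\mu=0$, where $\mathcal A=\theta N\partial_\mu$.

Letting $\delta\to0$ and then $t_1\to\infty$ gives $W^*\le Z$. If $cM\le\theta N$, the same argument applies to $Z-W^*$. Now set $\mu=0$. ∎

## IV. Scaling at the Edge

Put $\varepsilon=(\theta N)^{-1/3}$ and substitute
$$x\mapsto2\sqrt{\theta N}+\sqrt\varepsilon\,x,\qquad\zeta\mapsto\sqrt\varepsilon\,\zeta.$$
The Feller diffusion is invariant under this change of variables. The potential $V_1$ becomes
$$V^\varepsilon(x,z)=\frac z\theta\,v_\varepsilon(x+z),\qquad v_\varepsilon(y)=y+\frac{\varepsilon^2y^2}4+\frac{\varepsilon(1-\theta)}2.$$
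Define $P^\varepsilon_{T,z}$ and $Q^\varepsilon(T,z)$ as in (6), with weight $\exp(-\int_T^\infty V^\varepsilon(x,\zeta_x)\,dx)$. For $\varepsilon=0$ they are $P_{T,z}$ and $Q(T,z)$. In these symbols $P^0_{T,z}$ is reserved for the unweighted diffusion, as before.

We always assume $\varepsilon|1-\theta|\le2$ and $\varepsilon^2|T|\le2$. Then
$$v_\varepsilon(y)\ge y-1,\qquad v_\varepsilon\text{ is nondecreasing on }[T,\infty).\tag{20}$$
In the new variables, the restriction of $P_N$ to $[T,\infty)$ is a mixture of the $P^\varepsilon_{T,z}$. The exponent in (19) becomes $-I_s^\varepsilon$, where
$$I_s^\varepsilon=\int_s^\infty\zeta_x\Bigl[(x-s)\Bigl(1+\frac{\varepsilon^2}4\bigl(2x+2\zeta_x+\theta(x-s)\bigr)\Bigr)+\frac\varepsilon2\Bigr]dx.$$
We write $I_s=\int_s^\infty(x-s)\zeta_x\,dx$ for its value at $\varepsilon=0$.

We shall use the following facts, proved in Section VI.

(i) If $z\le z'$, then $P_{T,z}$ and $P_{T,z'}$ can be coupled so that $\zeta\le\zeta'$ everywhere.

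(ii) $E^\varepsilon_{T,z}\zeta_t\le C(1+|t|)$ for all $z\ge0$ and $t\ge T+1$. The constant depends only on an upper bound for $\theta$.

(iii) As $(\varepsilon,z')\to(0,z)$, the restriction of $P^\varepsilon_{T,z'}$ to $[T+1,\infty)$ converges in total variation to that of $P_{T,z}$.

(iv) There is at most one Gibbs state at each temperature.

*Proof of Theorem 1.* By (ii), for each $T$ the laws of $\zeta_T$ under the rescaled $P_N$ are tight. Pass to a subsequence along which they converge for every integer $T$.

By (iii), the restrictions of $P_N$ to $[T+1,\infty)$ then converge in total variation to the restriction of a mixture of the $P_{T,z}$. These limits are consistent. They define a law $P$ having the conditional distributions required of a Gibbs state.

By (2) and (18),
$$P(\zeta_s=0)=G_\theta(s)$$
at the continuity points of $G_\theta$. The right side tends to zero as $s\to-\infty$, so $\zeta$ is almost surely not identically zero. Thus $P$ is a Gibbs state, it is unique by (iv), and (8) holds.

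For fixed $s$ and small $\varepsilon$ we have $I_s^\varepsilon\ge0$. Also $I_s^\varepsilon\to I_s$ on every path that is eventually zero. Convergence in total variation therefore gives
$$E_Ne^{-I_s^\varepsilon}\to Ee^{-I_s}.$$
Apply Theorem 3 with $M$ equal to each of the integers adjacent to $\theta N/(\theta+1)$. For these $M$ we have $(\theta+1)M=\theta N+O(1)$, which changes the variable $s$ in (2) by $o(1)$. Both bounds therefore converge to $G_{\theta+1}(s)$ at its continuity points. This proves (7) at those points. Both sides of (7) are right-continuous, so it holds everywhere.

The same compactness argument applies to $P_{T,T^2}$ as $T\to-\infty$. We need only check that a limit gives no mass to the zero function. By (i) and (ii),
$$P_{T,T^2}(\zeta_s=0)\le P(\zeta_s=0)+P(\zeta_T>T^2)\le G_\theta(s)+\frac{C(1+|T|)}{T^2}.$$
So every subsequential limit is a Gibbs state, and by (iv) it equals $P$. ∎

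## V. The Zero Temperature Limit

For $\kappa>1$, let $h=h_\kappa$ be the solution of $h''=xh+2h^3$ that is asymptotic to $\kappa\,{\rm Ai}(x)$ at $+\infty$. By [10], it becomes infinite at a finite point $T_\kappa$. On $(T_\kappa,\infty)$ we have $h>q>0$, as one sees from
$$(h'q-hq')'=2hq(h^2-q^2).$$
By continuous dependence on $\kappa$, as $\kappa\downarrow1$ we have $T_\kappa\to-\infty$, and $h_\kappa\to q$ locally uniformly, with a uniform bound $O({\rm Ai}(x))$ at $+\infty$.

*Concentration around a classical solution.* Fix $\kappa$ and $T>T_\kappa$. Let $P^h$ be the law of
$$d\zeta=2(h'/h)\,\zeta\,dx+\sqrt{2\theta\zeta}\,dB,\qquad\zeta_T=h(T)^2.$$
Under $P^h$, the ratio $\zeta/h^2$ is a Feller diffusion run with the clock $\int_T^xh^{-2}$. Hence $\zeta$ dies in finite time, its mean is $h^2$, and
$${\rm Var}\,\zeta_x=2\theta h(x)^4\int_T^xh^{-2}\le C\theta(x-T)h(x)^2.\tag{21}$$
The constants in this paragraph depend on $\kappa$ and $T$, but not on $\theta$.

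Apply Girsanov's theorem on $\{\tau\le T'\}$ and let $T'\to\infty$. The density of $P^h$ with respect to $P^0_{T,h(T)^2}$ is
$$\exp\Bigl(\frac1\theta\int\frac{h'}h\,d\zeta-\frac1\theta\int\frac{h'^2}{h^2}\,\zeta\,dx\Bigr)={\rm const}\cdot\exp\Bigl(-\frac1\theta\int_T^\infty(x+2h^2)\,\zeta\,dx\Bigr).$$
Here we integrated by parts and used the Painlevé equation. Completing the square in (6) shows that $P_{T,h(T)^2}$ is proportional to $e^{-H/\theta}P^h$, where
$$H=\int_T^\infty(\zeta-h^2)^2\,dx.$$
By (21) and Jensen's inequality, $E^he^{-H/\theta}\ge e^{-C}$. Thus $P_{T,h(T)^2}\le e^CP^h$, and (21) gives
$$E_{T,h(T)^2}\int_T^\infty(x-T)\,|\zeta-h^2|\,dx=O(\sqrt\theta).\tag{22}$$

*Proof of Theorem 2.* In the Gibbs state, define
$$D_\pm=\int_s^\infty(x-s)\,(\zeta_x-q(x)^2)_\pm\,dx.$$
Given $\delta>0$, choose $\kappa$ so that $T_\kappa<s$ and $\int_s^\infty(x-s)(h^2-q^2)\,dx<\delta$. By (ii), we can then choose $T\in(T_\kappa,s)$ so close to $T_\kappa$ that $P(\zeta_T>h(T)^2)<\delta$ for all $\theta\le1$. From (i) and (22) we get
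$$\limsup_{\theta\to0}P(D_+>2\delta)\le\delta.$$
So $D_+\to0$ in probability.

By (3) and (7),
$$E\,e^{D_--D_+}=G_{1+\theta}(s)/G_1(s).$$
The right side tends to $1$. Indeed, by the variational characterization in [14], the lowest eigenvalue of the stochastic Airy operator is a concave, hence continuous, function of $\beta^{-1/2}$ for a fixed Brownian path. Since $e^{D_--D_+}\ge(1+D_-)e^{-D_+}$, it follows that $D_-\to0$ in probability as well. Applying this with $s-1$ in place of $s$ proves the theorem. ∎

## VI. Justification of (i)–(iv)

By (20), the weight defining $P^\varepsilon_{T,z}$ is bounded by a constant depending only on $T$ and $\theta$. Under this measure, $\zeta$ is a continuous strong Markov process whose transition law does not depend on $(T,z)$. By Girsanov's theorem, its generator on $z>0$ is
$$\mathcal G=\theta z\partial_z^2+2\theta z\,\frac{Q^\varepsilon_z}{Q^\varepsilon}\,\partial_z.$$

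*Proof of (i).* Run two copies independently until they meet, and together afterwards. ∎

*Proof of (ii).* Drop the superscript on $Q$. By (20), $Q(x,z)$ is nonincreasing in $x$ for $x\ge T$. The equation $Q_x+\theta zQ_{zz}=V^\varepsilon Q$ therefore gives
$$\theta^2Q_{zz}\ge(x+z-1)\,Q.$$
Fix $x$ and $z_0>0$ with $x+z_0>1$, and put $b=\sqrt{x+z_0-1}$. On $z\ge z_0$, the function $g=\theta Q_z+bQ$ satisfies $\theta g_z\ge bg$. If $g(z_0)$ were positive, $g$ would grow exponentially, which is impossible because $Q$ is bounded. Hence the drift in $\mathcal G$ is at most $-2z\sqrt{x+z-1}$ wherever $x+z>1$.

Let $L=2|t|+4$. For $x\in[t-1,t]$ and $z\ge L$, the drift is at most $-z^{3/2}$. For $\phi(z)=(z-L)_+^2$ and $z>L$, we thus have
$$\mathcal G\phi\le2\theta z-2(z-L)z^{3/2}.$$
Treating $z-L\ge2\theta$ and $z-L<2\theta$ separately gives $\mathcal G\phi\le CL-\phi^{5/4}$. This also holds for $z<L$.

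With $\rho=x-t+1\in[0,1]$, it follows that
$$(\partial_x+\mathcal G)(\rho^5\phi)\le CL+5\rho^4\phi-(\rho^4\phi)^{5/4}\le CL+256.$$
Itô's formula, localization and Fatou's lemma give $E\phi(\zeta_t)\le CL+256$, whatever the value of $\zeta_{t-1}$. This implies (ii). ∎

*Proof of (iii).* By the branching property, we can couple Feller diffusions started from $z$ and $z'$ so that their difference is a Feller diffusion started from $|z-z'|$. The supremum of the difference tends to zero in probability. The difference is absorbed by time $T+1$ with probability $e^{-|z-z'|/\theta}\to1$.

The two weights are uniformly bounded. Their difference tends to zero in probability, because the paths have bounded support. So the unnormalized measures converge in total variation on $[T+1,\infty)$. Since $Q(T,z)>0$, the normalized ones do too. ∎

For (iv), let $\zeta$ and $\tilde\zeta$ be independent samples from two Gibbs states at the same temperature.

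*Lemma 3.* Almost surely on the event $\{\zeta_s>0,\ \tilde\zeta_s>0\}$, the two paths meet somewhere in $(-\infty,s]$.

*Proof.* Fix $T<s$ and condition on positive values of $\zeta_T$ and $\tilde\zeta_T$. Until both paths are absorbed, put
$$S=\zeta+\tilde\zeta,\qquad\eta=\frac{\zeta-\tilde\zeta}S,\qquad A_x=\theta\int_T^x\frac{dr}{S_r}.$$

First consider two unweighted Feller diffusions. We use the skew product decomposition of squared Bessel processes, as in [20]. By Itô's formula, $S$ and $\eta$ are orthogonal local martingales with
$$d\langle S\rangle=2S^2\,dA,\qquad d\langle\eta\rangle=2(1-\eta^2)\,dA.$$
In the clock $A$ these equations are decoupled and have a unique law, so the two processes are independent. The clock is determined by $S$. Hence, given $S$, the process $\eta$ is a Wright–Fisher diffusion with generator $(1-\eta^2)\partial_\eta^2$, absorbed at $\pm1$ and run with the clock $A$.

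Write $E^S$ for this conditional expectation. Under it,
$$e^{2A_x}(1-\eta_x^2)\qquad\text{and}\qquad e^{6A_x}\eta_x(1-\eta_x^2)\tag{23}$$
are martingales.

Now restore the weights. Since $\zeta^2+\tilde\zeta^2=\frac12S^2(1+\eta^2)$, their effect on the conditional law of $\eta$ given $S$ is to tilt it by
$$\Psi=\exp\Bigl(-\frac1{2\theta}\int_T^\infty S^2\eta^2\,dx\Bigr).$$
This is a decreasing functional of $|\eta|$.

Fix $S$ with $S_s>0$. Let $\Omega_T$ be the event that $\eta$ has no zero in $[T,s]$. Let $\hat E$ denote $E^S$ tilted by $1-\eta_s^2$ and normalized. Using (23), with the second martingale stopped at the first zero of $\eta$, we obtain
$$\hat E\bigl[1_{\Omega_T}|\eta_s|\bigr]=|\eta_T|\,e^{-4A_s}.$$

Under $\hat E$, the process $|\eta|$ is continuous and strong Markov. It is therefore stochastically monotone, by the coupling used for (i). Its values at finitely many times can thus be generated as increasing functions of independent uniform variables. By Harris's inequality, an increasing and a decreasing function of these values are negatively correlated.

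This extends to $1_{\Omega_T}|\eta_s|$ and $\Psi$. To see it, approximate $1_{\Omega_T}$ by $\min(1,j\min_{[T,s]}|\eta|)$ with $j\to\infty$, and discretize time. Hence
$$\hat E\bigl[1_{\Omega_T}|\eta_s|\Psi\bigr]\le e^{-4A_s}\hat E\Psi.$$
Undoing the tilt gives
$$E^S\bigl[1_{\Omega_T}|\eta_s|(1-\eta_s^2)\Psi\bigr]\le e^{-4A_s}E^S\bigl[(1-\eta_s^2)\Psi\bigr]\le e^{-4A_s}E^S\Psi.$$
Divide by $E^S\Psi$ and average over $S$ and the initial values. For the two Gibbs samples, this yields
$$E\bigl[1_{\Omega_T}|\eta_s|(1-\eta_s^2);\,S_s>0\bigr]\le E\Bigl[\exp\Bigl(-4\theta\int_T^s\frac{dx}{S_x}\Bigr);\,S_s>0\Bigr].\tag{24}$$
(If one of the initial values is zero, the integrand on the left vanishes.)

Put $s'=\min(s,-1)$. For $T<s'$, the Cauchy–Schwarz inequality gives
$$\Bigl(\log\frac T{s'}\Bigr)^2\le\int_T^{s'}\frac{dx}{S_x}\cdot\int_T^{s'}\frac{S_x}{x^2}\,dx.$$
By (ii), the last integral has expectation $O(\log|T|)$. So $\int_T^sdx/S_x\to\infty$ in probability on $\{S_s>0\}$, and the right side of (24) tends to zero as $T\to-\infty$.

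If both paths are positive at $s$ and do not meet in $(-\infty,s]$, then every $\Omega_T$ occurs and $0<|\eta_s|<1$. By (24), this event has probability zero. ∎

*Proof of (iv).* Neither path is identically zero, and zero is absorbing. So both are positive at all sufficiently negative integers. By Lemma 3, they meet almost surely in $(-\infty,s]$, for every $s$.

Let $\sigma_T$ be their first meeting time in $[T,\infty)$. Then $P(\sigma_T>s)\to0$ as $T\to-\infty$. By the strong Markov property, we may let the second path follow the first after $\sigma_T$ without changing its law. The two Gibbs states therefore differ on $[s,\infty)$ by at most $P(\sigma_T>s)$ in total variation. Letting $T\to-\infty$ shows that they coincide there, and $s$ is arbitrary. ∎

## References

[1] M. Bershtein and A. Shchechkin, Painlevé equations from Nakajima–Yoshioka blowup relations, *Lett. Math. Phys.* 109 (2019).

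[2] A. Bloemendal and B. Virág, Limits of spiked random matrices I, *Probab. Theory Related Fields* 156 (2013).

[3] A. Comtet, P. Le Doussal and N. R. Smith, The Tracy–Widom distribution at large Dyson index, arXiv:2510.14433.

[4] X. Duan, Tail asymptotics of the Tracy–Widom $\beta$ distribution to all orders, arXiv:2612.41254.

[5] I. Dumitriu and A. Edelman, Matrix models for beta ensembles, *J. Math. Phys.* 43 (2002).

[6] P. J. Forrester and E. M. Rains, A Fuchsian matrix differential equation for Selberg correlation integrals, *Commun. Math. Phys.* 309 (2012).

[7] P. Goddard, A. Kent and D. Olive, Unitary representations of the Virasoro and super-Virasoro algebras, *Commun. Math. Phys.* 103 (1986).

[8] V. Gorin and M. Shkolnikov, Stochastic Airy semigroup through tridiagonal matrices, *Ann. Probab.* 46 (2018).

[9] T. Grava, A. Its, A. Kapaev and F. Mezzadri, On the Tracy–Widom$_\beta$ distribution for $\beta=6$, arXiv:1607.01351.

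[10] S. P. Hastings and J. B. McLeod, A boundary value problem associated with the second Painlevé transcendent and the Korteweg–de Vries equation, *Arch. Rational Mech. Anal.* 73 (1980).

[11] R. van der Hofstad, F. den Hollander and W. König, Central limit theorem for the Edwards model, *Ann. Probab.* 25 (1997).

[12] A. Its and A. Prokhorov, On $\beta=6$ Tracy–Widom distribution and the second Calogero–Painlevé system, arXiv:2010.06733.

[13] H. Nakajima and K. Yoshioka, Instanton counting on blowup I, *Invent. Math.* 162 (2005).

[14] J. Ramírez, B. Rider and B. Virág, Beta ensembles, stochastic Airy spectrum, and a diffusion, *J. Amer. Math. Soc.* 24 (2011).

[15] D. Revuz and M. Yor, *Continuous Martingales and Brownian Motion*, 3rd ed., Springer, 1999.

[16] I. Rumanov, Classical integrability for beta-ensembles and general Fokker–Planck equations, arXiv:1306.2117; Painlevé representation of Tracy–Widom$_\beta$ distribution for $\beta=6$, arXiv:1408.3779.

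[17] C. A. Tracy and H. Widom, Level-spacing distributions and the Airy kernel, *Commun. Math. Phys.* 159 (1994).

[18] C. A. Tracy and H. Widom, On orthogonal and symplectic matrix ensembles, *Commun. Math. Phys.* 177 (1996).

[19] D. Wang and S.-X. Xu, The Tracy–Widom distribution for $\beta=2n$ and the matrix Painlevé II equation, arXiv:2612.26475.

[20] J. Warren and M. Yor, The Brownian burglar: conditioning Brownian motion by its local time process, *Séminaire de Probabilités XXXII*, Springer, 1998.
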